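\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\title{Infinite powers of regular $\mathbb{Q}$-algebras have finite weak dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\lotimes}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
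\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\wdim}{w.dim}
\DeclareMathOperator*{\ulim}{ulim}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]
  {\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{introcor}[1]
  {\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $R$ be a regular Noetherian $\QQ$-algebra of finite dimension $d\geq 2$.
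We show that $R^{\NN}$ and the nonprincipal ultrapowers of $R$ have weak global
dimension exactly $2d-2$. For $d\geq 3$ these rings are not coherent. The upper
bound comes from a version of the syzygy theorem whose bounds do not depend on
the degrees of the polynomials involved. The same argument shows that the inner
rank of a matrix over $\CC[x_1,\dots,x_d]$ is bounded by a polynomial in its
rank.
\end{abstract}

\section{Introduction}

The \emph{weak global dimension} $\wdim A$ of a commutative ring $A$ is the
supremum of the integers $i$ for which $\Tor_i^A$ is not identically zero. For a
regular Noetherian ring $R$ it equals $\dim R$. A basic problem in
model-theoretic algebra is to determine what happens to homological dimensions
when $R$ is replaced by an ultrapower, or by the power $R^{\NN}$; see
\cite{JL89} for this subject. By work of Soublin \cite{Sou70}, $R^{\NN}$ is
coherent exactly when the number of generators for the syzygies of $r$ elements
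of $R$ can be bounded in terms of $r$. Regular rings of dimension at most $2$
have this property, and for them $\wdim R^{\NN}=\dim R$. No Noetherian ring of
larger dimension has it (see \cite[\S 6.1]{Gla89} or \cite[\S 2]{Asc05}).
Free resolutions over the factors then no longer assemble to free resolutions
over the product, and we know of no finite bound in the literature even for
$\CC[x,y,z]^{\NN}$. This paper solves the problem in characteristic zero.

\begin{introthm}{\ref{thm:main}}
Let $d\geq 2$.
\begin{enumerate}
\item[{\em (i)}] Any product or ultraproduct of regular $\QQ$-algebras of
dimension at most $d$ has weak global dimension at most $2d-2$.
\item[{\em (ii)}] If $R$ is any regular ring of dimension $d$, then $R^{\NN}$
and the ultrapowers of $R$ along nonprincipal ultrafilters on $\NN$ have weak
global dimension at least $2d-2$.
\end{enumerate}
In particular, equality holds in (ii) when $R$ contains $\QQ$.
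\end{introthm}

\noindent For example, $\wdim\CC[x,y,z]^{\NN}=4$. No excellence hypothesis is
needed. Our proof of (i) does use characteristic zero, and it does not decide
whether $\ZZ[x,y]^{\NN}$ has finite weak global dimension.

Behind (i) is a statement about polynomial rings. Call a bounded complex of
finite free modules a \emph{finite free complex}, and call the sum of the ranks
of its terms its \emph{size}. By a theorem of Bruns \cite{Bru76}, the homology
of a complex of given size over $k[x,y,z]$ can need arbitrarily many generators.
The classical bounds on syzygies, for which see \cite{Asc05}, accordingly
involve the degrees of the matrix entries. We show that homology in high degrees
can nevertheless be killed at a cost that depends only on the size.

\begin{introthm}{\ref{thm:syzygy}}
For every $d\geq 1$ there is a constant $c$ with the following property. Let $k$
be a field of characteristic $0$, let $T$ be $k[x_1,\dots,x_d]$ or its
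localization at a prime, and let $C$ be a finite free complex over $T$ in
nonnegative degrees, of size at most $r$. If $i\geq\max(d-1,1)$, then
$C\to H_0(C)$ factors through a finite free complex $C'$ in nonnegative degrees,
of size at most $(r+1)^c$, such that $H_i(C)\to H_i(C')$ is zero.
\end{introthm}

The method also applies to a single matrix. The \emph{inner rank} of a matrix
is the least rank of a free module through which it factors. It equals the rank
over a polynomial ring in two variables over a field, but not in three
\cite{DS78}.

\begin{introcor}{\ref{cor:inner}}
For every $d\geq 1$ there is a constant $c$ such that, for any field $k$ of
characteristic $0$, a matrix of rank $r$ over $k[x_1,\dots,x_d]$ has inner rank
at most $(r+1)^c$.
\end{introcor}

Over a valuation ring, $r$ vectors have at most $r$ generating syzygies. So
syzygies become boundedly generated after a blow-up $Y\to X$, and one can hope
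to return to $X$ by means of the splitting of $\cO_X\to\bR\Gamma(Y,\cO_Y)$. The
obstacle is that the ideal being blown up has no resolution of bounded size. To
get around this we adjoin a variable $s$ and work modulo $s^N$. A homology class
defined over $k[x]$ vanishes as soon as it is killed there by $s^{N-1}$, so we
can afford errors that are killed by a smaller power of $s$. Modulo $s^N$ it
turns out to be enough to blow up ideals that are invariant under the
translations $x\mapsto x+s^{\delta}u$, with $\delta\leq d+1$
(Lemmas \ref{lem:span} and \ref{lem:kernel}). The Rees valuations of such ideals
have small discrepancy. As a result, the ideals have approximate roots
(Lemma \ref{lem:roots}), and from these we obtain complexes of bounded size that
resolve them up to an error $s^{O(\sqrt N)}$ (Proposition \ref{prop:perfect}).

The use of multiplier ideals as approximate roots goes back to Demailly
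\cite{Dem92} and, in algebraic form, to \cite{DEL00,ELS03}. The exact sequences
in Proposition \ref{prop:perfect} are variants of the Skoda complexes of
\cite[\S 9.6]{Laz04}. Truncated Taylor expansions are used in \cite{EGOW} to
decompose polynomial matrices of low rank, with bounds that depend on the
degree. Part (ii) of Theorem \ref{thm:main} relies on a weak form of Bruns's
construction.

\section{Preliminaries}

Rings are commutative and regular rings are Noetherian. Complexes are graded
homologically, with $(C[j])_i=C_{i-j}$. We write $\bD(A)$ for the derived
category of $A$, $\fd$ for flat dimension, $(-)^\vee$ for the dual, and
$\overline{\fa}$ for the integral closure of an ideal $\fa$. A morphism in
$\bD(A)$ out of a finite free complex is represented by a chain map.

Until the end of Section \ref{sec:syzygy}, $k$ is a field of characteristic $0$,
$d\geq 1$, and
\[
R=k[x_1,\dots,x_d],\qquad S=R[s],\qquad K=\Frac S,\qquad n=\dim S=d+1.
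\]
We let $\partial_i=\partial/\partial x_i$ act on $K$.

\subsection{Generation by few sections}

The following dimension count is standard.

\begin{lemma}\label{lem:generic}
Let $Y$ be a $k$-variety of dimension $n$ and $\cF$ a coherent sheaf whose stalks
can be generated by $\rho$ elements. If a $k$-vector space $V$ of global
sections generates $\cF$, then so do some $\rho+n$ elements of $V$.
\end{lemma}

\begin{proof}
We may assume $V$ is finite dimensional. The pairs in $Y\times V^{\rho+n}$ for
which the sections fail to generate at the point form a closed subset. Its fibers
over $Y$ are empty or of codimension at least $n+1$. Hence it does not dominate
$V^{\rho+n}$, and $k$ is infinite.
\end{proof}

\subsection{Multiplier ideals}

Let $\fa\subseteq S$ be a nonzero ideal and $\pi\colon X'\to X=\Spec S$ a log
resolution, with $\fa\cO_{X'}=\cO_{X'}(-F)$. For rational $t\geq 0$ put
\[
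\cJ(\fa^t)=\Gamma\bigl(X',\cO_{X'}(K_{X'/X}-\lfloor tF\rfloor)\bigr)\subseteq S .
\]
We need the following facts from \cite[Ch.~9]{Laz04}. They hold over any field of
characteristic $0$, since multiplier ideals commute with field extension.
\begin{enumerate}
\item[(J1)] $\cJ(\fa^t)$ is independent of $\pi$, and so is compatible with
automorphisms of $S$. If $\fa\subseteq\overline{\fb}$, then
$\cJ(\fa^t)\subseteq\cJ(\fb^t)$. Also $\fa\subseteq\cJ(\fa)$, and
$\cJ(f\fa)=f\cJ(\fa)$ for $0\neq f\in S$.
\item[(J2)] Let $v$ be the order of vanishing along a prime divisor on a normal
birational model $Y\to X$, and let $k_v$ be the coefficient of this divisor in
$K_{Y/X}$. Then $v(\cJ(\fa^t))>t\,v(\fa)-k_v-1$.
\item[(J3)] (Local vanishing, \cite[Thm.~9.4.1]{Laz04}.)
$R^i\pi_*\cO_{X'}(K_{X'/X}-\lfloor tF\rfloor)=0$ for $i>0$.
\item[(J4)] (Subadditivity, \cite{DEL00}.) $\cJ(\fa)\subseteq\cJ(\fa^{1/m})^m$
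for every $m\geq 1$.
\end{enumerate}

We also use that $S$ has rational singularities, in the form considered in
\cite{Kov00}.

\begin{lemma}\label{lem:split}
If $Y$ is a variety and $Y\to\Spec S$ is proper and birational, then
$S\to\bR\Gamma(Y,\cO_Y)$ has a left inverse in $\bD(S)$.
\end{lemma}

\begin{proof}
For a resolution $Y'\to Y$, the composite
$S\to\bR\Gamma(Y,\cO_Y)\to\bR\Gamma(Y',\cO_{Y'})$ is an isomorphism.
\end{proof}

\subsection{Perfectness up to a power of $s$}

\begin{definition}
An object $E$ of $\bD(S)$ is \emph{$(e,r)$-perfect} if $s^e\colon E\to E$ factors
in $\bD(S)$ through a finite free complex of size at most $r$.
\end{definition}

\begin{lemma}\label{lem:cones}
Suppose that $E$ is $(e,r)$-perfect and $E'$ is $(e,r')$-perfect.
\begin{enumerate}
\item[{\em (a)}] $E\oplus E'$ is $(e,r+r')$-perfect.
\item[{\em (b)}] If $E$ is a module and $s^aE\subseteq M\subseteq E$, then $M$ is
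$(e+a,r)$-perfect.
\item[{\em (c)}] The cone $E''$ of any map $f\colon E\to E'$ is
$(4e,r+r')$-perfect.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear, and for (b) use
$M\to E\xrightarrow{s^e}E\xrightarrow{s^a}M$. For (c), factor $s^e$ as
$E\xrightarrow{a}Q\xrightarrow{b}E$ and as
$E'\xrightarrow{a'}Q'\xrightarrow{b'}E'$. Let $Q''$ be the cone of
$a'fb\colon Q\to Q'$. The pairs $(a,s^ea')$ and $(s^eb,b')$ extend to morphisms of
triangles. Their composite is an endomorphism $(s^{2e},s^{2e},h)$ of the triangle
$E\to E'\to E''$, where $h$ factors through $Q''$. The map $h-s^{2e}$ factors
through $E''\to E[1]$, and its composite with $E''\to E[1]$ is zero. Thus
$(h-s^{2e})^2=0$, and $s^{4e}=h(2s^{2e}-h)$ factors through $Q''$.
\end{proof}

\section{Some finiteness properties of stable ideals}

\subsection{Approximate roots}

\begin{definition}
Let $\delta\geq 0$ be an integer. An ideal of $S$, or an $S$-subalgebra of $K$,
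is \emph{$\delta$-stable} if it is preserved by
$s^\delta\partial_1,\dots,s^\delta\partial_d$.
\end{definition}

By Taylor's formula, an ideal is $\delta$-stable if and only if it is invariant
under the automorphisms $x\mapsto x+s^\delta u$ of $S$, for $u\in k^d$. Products
and multiplier ideals of $\delta$-stable ideals are therefore $\delta$-stable.
A $\delta$-stable ideal is also $(\delta+1)$-stable.

\begin{lemma}\label{lem:blowup}
The local rings of the normalized blow-up of a nonzero $\delta$-stable ideal
$\fa$ are $\delta$-stable.
\end{lemma}

\begin{proof}
Let $\theta=s^\delta\partial_i$ and $f,g\in\fa$ with $g\neq0$. Then
$\theta(f/g)=\theta(f)/g-(f/g)(\theta(g)/g)$, so $\theta$ preserves $S[\fa/g]$.
A derivation of a Noetherian domain containing $\QQ$ preserves its normalization
\cite{Sei66}, and hence all localizations of the normalization.
\end{proof}

\begin{lemma}\label{lem:roots}
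Let $\fa$ be a $\delta$-stable ideal containing a power of $s$, and put
$\kappa=d\delta+1$. For $m\geq 1$, the $\delta$-stable ideal
$\fb=\cJ(\fa^{1/m})$ satisfies
\[
\fa\subseteq\fb^m\qquad\text{and}\qquad s^{\kappa m}\fb^m\subseteq\overline{\fa}.
\]
If $s^{am}\in\fa$, then $s^a\in\fb$.
\end{lemma}

\begin{proof}
The first inclusion follows from (J1) and (J4). The last assertion holds because
$\cJ((s^{am})^{1/m})=(s^a)$.

The second inclusion can be checked at each Rees valuation $v$ of $\fa$. Its
valuation ring $\cO$ is $\delta$-stable by Lemma \ref{lem:blowup}, and $v(s)>0$.
Let $t$ be a uniformizer, and let $u_1,\dots,u_d$ lift a transcendence basis of
the residue field. Then $dt,du_1,\dots,du_d$ is a basis of $\Omega_{\cO/k}$, and
\[
dx_1\wedge\dots\wedge dx_d\wedge ds=f\,dt\wedge du_1\wedge\dots\wedge du_d
\qquad\text{with } v(f)=k_v .
\]
Contracting with the $d$ derivations $s^\delta\partial_i$ of $\cO$ gives
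$s^{d\delta}\,ds\in f\,\Omega_{\cO/k}$. As the characteristic is $0$, the
coefficient of $dt$ in $ds$ has valuation $v(s)-1$. Hence
$k_v+1\leq\kappa\,v(s)$. Now (J2) gives $v(\fb)>v(\fa)/m-\kappa\,v(s)$, as
required.
\end{proof}

\subsection{Stable ideals are nearly perfect}

\begin{proposition}\label{prop:perfect}
Given $\delta\geq0$ and $h\geq 1$, there is an integer $c=c(d,\delta,h)$ such
that the following hold for every $m\geq 2$ and every $\delta$-stable ideal $\fa$
containing $s^{m^h}$.
\begin{enumerate}
\item[{\em (a)}] $\cJ(\fa^j)$ is $(cm,m^c)$-perfect for $j=0,\dots,n$.
\item[{\em (b)}] The map $s^{cm}\colon\fa\to\overline{\fa}$ factors in $\bD(S)$
through a finite free complex of size at most $m^c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lem:roots} with exponent $1$ gives $\fa\subseteq\cJ(\fa)$ and
$s^\kappa\cJ(\fa)\subseteq\overline{\fa}$. So (b) follows from (a), after
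increasing $c$. We prove (a) by induction on $h$. If $h=1$, then
$s^{mn}S\subseteq\cJ(\fa^j)\subseteq S$ and Lemma \ref{lem:cones}(b) applies.

Let $h>1$ and $\fb=\cJ(\fa^{1/m})$. This ideal is $\delta$-stable and contains
$s^{m^{h-1}}$. So $\cJ(\fb^0),\dots,\cJ(\fb^n)$ are $(c'm,m^{c'})$-perfect, where
$c'=c(d,\delta,h-1)$. We next treat $\cJ(\fb^\ell)$ for $n<\ell\leq mn$.

On $\PP^n$, the linear resolution of the $(\ell-n)$-th power of the irrelevant
ideal gives an exact sequence
\[
0\to\cO^{b_n}\to\cO(1)^{b_{n-1}}\to\dots\to\cO(n)^{b_0}\to\cO(\ell)\to0,
\qquad b_i=\binom{\ell}{n-i}\binom{\ell-n+i-1}{i}\leq\ell^n .
\]
Let $X'\to X$ be a log resolution of $\fb$. By Lemma \ref{lem:generic}, the line
bundle $\fb\cO_{X'}$ is the pullback of $\cO(1)$ along a morphism $X'\to\PP^n$.
Pull back the sequence, which stays exact because its terms are vector bundles,
and twist by $K_{X'/X}$. By (J3) the terms have no higher cohomology. Taking
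global sections gives an exact sequence
\[
0\to\cJ(\fb^0)^{\oplus b_n}\to\dots\to\cJ(\fb^n)^{\oplus b_0}\to\cJ(\fb^\ell)\to0 .
\]
By Lemma \ref{lem:cones}(a) and (c), $\cJ(\fb^\ell)$ is thus
$\bigl(4^nc'm,\ (n+1)(mn)^nm^{c'}\bigr)$-perfect for all $0\leq\ell\leq mn$.

Finally, for $j\leq n$, Lemma \ref{lem:roots} and (J1) give
\[
s^{\kappa mj}\cJ(\fb^{mj})\subseteq\cJ(\fa^j)\subseteq\cJ(\fb^{mj}).
\]
We conclude by Lemma \ref{lem:cones}(b). Constant factors in the size can be
absorbed into $m^c$ because $m\geq2$.
\end{proof}

\subsection{Linear algebra modulo $s^N$}

We now show that blow-ups of stable ideals suffice to make submodules and
kernels boundedly generated modulo $s^N$. The ideals will be generated by minors
of matrices of Taylor coefficients.

Fix $N\geq1$ and $\delta\geq0$, and let $\eta=(\eta_1,\dots,\eta_d)$ be new
variables. Consider the $k[s]$-algebra homomorphism
\[
K\to K[[\eta]],\qquad
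f\mapsto f^\eta=\sum_\alpha s^{(\delta+1)|\alpha|}\,
\frac{\partial^\alpha f}{\alpha!}\,\eta^\alpha ,
\]
and let $\tau(f)$ be the part of $f^\eta$ of degree less than $N$ in $\eta$.
Setting $\eta=0$ in $\tau(f)$ recovers $f$. If $\cO\subseteq K$ is a
$\delta$-stable $S$-subalgebra, then
\begin{equation}\label{eq:taylor}
\tau(f)\in\cO[\eta]\quad\text{and}\quad
f^\eta\equiv\tau(f)\pmod{s^N\cO[[\eta]]}\qquad\text{for all } f\in\cO .
\end{equation}

Let $W\subseteq S[\eta]$ be the free $S$-module of polynomials of degree less
than $N$ in $\eta$. Its rank $\nu$ is at most $N^d$. For $u\in k^d$ let
$\gamma_u$ be the automorphism
\[
x\mapsto x+s^{\delta+1}u,\qquad\eta\mapsto\eta-u
\]
of $S[\eta]$. It preserves $S$ and $W$, and it fixes
$f^\eta=f(x+s^{\delta+1}\eta)$ for $f\in R$.

For a submodule $E$ of a free $S$-module of rank $q$, let $\det E\subseteq S$ be
the ideal generated by the determinants of $q$-tuples of elements of $E$.
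Suppose $\det E\neq0$ and that one such determinant generates $\det E$ in a local
ring of its blow-up. Then by Cramer's rule the corresponding tuple is a basis of
the span of $E$ over that local ring.

\begin{lemma}\label{lem:span}
Let $Z\subseteq R^b$ be a submodule of rank $a$, and put $\rho=a\nu$. There are a
$1$-stable ideal $\fa$ containing $s^{N\rho}$ and elements
$z_1,\dots,z_{\rho+n}\in Z$ such that
\[
Z\subseteq\sum_i\cO'z_i+s^N(\cO')^b
\]
for every local $S$-subalgebra $\cO'\subseteq K$ in which $\fa$ becomes
principal.
\end{lemma}

\begin{proof}
Take $\delta=0$ and $U=W^b$. Let $E_0\subseteq U$ be the $S$-span of the vectors
$\tau(z)$, $z\in Z$. Choose $\zeta_1,\dots,\zeta_a\in Z$ spanning $Z$ over
$\Frac R$. Since $\tau\colon K\to K[\eta]/(\eta)^N$ is a ring homomorphism, $E_0$
lies in the $K[\eta]/(\eta)^N$-span of the $\tau(\zeta_i)$. So $E_0$ has rank at
most $\rho$.

Put $E=E_0+s^NU$. Let $I_j$ be the ideal of $j\times j$ minors of a matrix of
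generators of $E_0$, with $I_0=S$. As $I_j=0$ for $j>\rho$, we have
\[
\det E=s^{N(b\nu-\rho)}\fa,\qquad\text{where}\qquad
\fa=\sum_{j=0}^{\rho}s^{N(\rho-j)}I_j\ni s^{N\rho}.
\]
By \eqref{eq:taylor} for $\cO=S$, we have $\gamma_u\tau(z)\equiv\tau(z)$ modulo
$s^NU$. Hence $E$, $\det E$ and $\fa$ are invariant under every $\gamma_u$, so
$\fa$ is $1$-stable.

Let $Y$ be the blow-up of $\fa$. Locally, the subsheaf $E\cO_Y$ of
$U\otimes\cO_Y$ has a basis consisting of vectors $\tau(z)$ and elements of
$s^NU$. At most $\rho$ of them are of the first kind. So
Lemma \ref{lem:generic} applies to $E\cO_Y/s^N(U\otimes\cO_Y)$, and shows that it
is generated by $\tau(z_1),\dots,\tau(z_{\rho+n})$ for suitable $z_i\in Z$.
Setting $\eta=0$ proves the assertion for the local rings of $Y$. Every $\cO'$ as
in the statement contains one of these.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $\Phi\colon R^a\to R^b$ be a matrix, and put $\rho=a\nu$. There are a
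$(\delta+1)$-stable ideal $\fa$ containing $s^{N\rho}$ and vectors
\[
\beta_1,\dots,\beta_{\rho+n}\in\fa S^a\qquad\text{with}\qquad
\Phi\beta_i\in s^N\fa S^b
\]
that have the following property. Let $\cO\subseteq\cO'$ be $S$-subalgebras of
$K$, where $\cO$ is $\delta$-stable and $\cO'$ is local with $\fa\cO'=g\cO'$.
Then every $z\in\cO^a$ with $\Phi z\in s^N\cO^b$ is an $\cO'$-linear combination
of the $\beta_i/g$.
\end{lemma}

\begin{proof}
Let $U=W^a$, which is free of rank $\rho$. Let $E\subseteq U^\vee$ be generated by
$s^NU^\vee$ and the functionals
\[
w\mapsto\lambda(\Phi^\eta w),\qquad\lambda\in\Hom_S(S[\eta]^b,S).
\]
Since $\gamma_u$ fixes the matrix $\Phi^\eta$, conjugation by $\gamma_u$ preserves
$E$. So $\fa=\det E$ is $(\delta+1)$-stable, and it contains $s^{N\rho}$.

For $\ell_1,\dots,\ell_{\rho-1}\in E$, define $w\in U$ by
\[
\ell(w)=s^N\det(\ell_1,\dots,\ell_{\rho-1},\ell)\qquad\text{for all }\ell\in U^\vee .
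\]
Let $V$ be the $k$-span of these vectors. Every $w\in V$ lies in $\fa U$, because
$s^NU^\vee\subseteq E$. It also satisfies $E(w)\subseteq s^N\fa$, and so
$\Phi^\eta w\in s^N\fa S[\eta]^b$.

Let $y$ be a point of the blow-up $Y$ of $\fa$. Choose
$\ell_1,\dots,\ell_\rho\in E$ whose determinant $g$ generates $\fa\cO_{Y,y}$. They
form a basis of $E\cO_{Y,y}$. The vectors $w^{(i)}\in V$ obtained by omitting
$\ell_i$ satisfy $\ell_i(w^{(i)})=\pm s^Ng$ and $\ell_j(w^{(i)})=0$ for $j\neq i$.
Hence for every ring $\cO'$ between $\cO_{Y,y}$ and $K$, the $w^{(i)}/g$ are a
basis of
\[
L(\cO')=\{w\in U\otimes_SK: E(w)\subseteq s^N\cO'\},
\]
and this module contains $g^{-1}V$. In particular, $V$ generates a vector bundle
of rank $\rho$ on $Y$. By Lemma \ref{lem:generic} this bundle is generated by some
$w_1,\dots,w_{\rho+n}\in V$, and then the $w_i/g$ generate $L(\cO')$. Let
$\beta_i$ be the value of $w_i$ at $\eta=0$.

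Now let $\cO$, $\cO'$ and $z$ be as in the statement, so that $\cO'$ contains some
$\cO_{Y,y}$. By \eqref{eq:taylor},
\[
\Phi^\eta\tau(z)\equiv\Phi^\eta z^\eta=(\Phi z)^\eta\equiv0\pmod{s^N\cO[[\eta]]^b}.
\]
As $\tau(z)$ has coefficients in $\cO$, it follows that $\tau(z)\in L(\cO')$.
Write $\tau(z)$ as a combination of the $w_i/g$ and set $\eta=0$.
\end{proof}

Note that the number $b$ does not appear in the bounds of either lemma.

\section{A uniform syzygy theorem}\label{sec:syzygy}

\subsection{Covering homology by a small complex}

\begin{theorem}\label{thm:cover}
There is a constant $c$, depending only on $d$, with the following property. Let
$r\geq1$, and let $D$ be a finite free complex over $R$ such that
$D_1,\dots,D_d$ have rank at most $r$. Let $Z\subseteq D_0$ be a submodule of rank
at most $r$ consisting of cycles. Then there is a map $Q\to D$ from a finite free
complex of size at most $(r+1)^c$ such that the image of $H_0(Q)\to H_0(D)$
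contains the classes of all elements of $Z$.
\end{theorem}

\begin{proof}
Let $m\geq\max(r,2)$ be an integer, to be chosen at the end, and put $N=m^2$. Call
a quantity \emph{moderate} if it is bounded by a power of $m$ whose exponent
depends only on $d$.

We will construct complexes $D=D^{-1}\subseteq D^0\subseteq\dots\subseteq D^d$,
where $D^j$ is the cone of a map to $D^{j-1}$ from a finite free complex of
moderate size. Along with $D^j$ we construct a $(j+1)$-stable ideal $\fa_j$
containing a power of $s$. Let $Y_j$ be the normalized blow-up of
$\fa_0\cdots\fa_j$. Its local rings are $(j+1)$-stable by Lemma \ref{lem:blowup},
and $\fa_j$ is principal in them. For a point of $Y_j$, write
$\cO_0\subseteq\dots\subseteq\cO_j$ for the local rings of $Y_0,\dots,Y_j$ at its
images. We will arrange the following at every such point, where $e=c_1m$ and
$c_1$ depends only on $d$.
\begin{enumerate}
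\item[($*_0$)] $Z$ maps to zero in $H_0(D^0\otimes_R\cO_0/s^N)$.
\item[($*_j$)] For $1\leq j\leq d$, the map
$H_j(D^{j-1}\otimes_R\cO_{j-1}/s^N)\to H_j(D^j\otimes_R\cO_j/s^N)$ is killed by
$s^e$.
\end{enumerate}

\smallskip
\emph{Step 1: degree $0$.} Apply Lemma \ref{lem:span} to $Z\subseteq D_0$. This
gives $\fa_0$ and a moderate number of cycles $z_i$. Let $D^0$ be the cone of the
map $\bigoplus_iR\to D$ that they define. Then ($*_0$) holds.

\smallskip
\emph{Step 2: degree $j$, for $1\leq j\leq d$.} The module $D^{j-1}_j$ has moderate
rank. Apply Lemma \ref{lem:kernel}, with $\delta=j$, to the differential
$D^{j-1}_j\to D^{j-1}_{j-1}$. We get a $(j+1)$-stable ideal $\fa=\fa_j$ and a
moderate number of classes
\[
\beta_i\in H_j(D^{j-1}\otimes_R\fa/s^N\fa).
\]
Here $\fa$ contains $s^{m^h}$ for some $h$ depending only on $d$. So by
Proposition \ref{prop:perfect}(b), if $c_1$ is large enough in terms of $d$, then
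$s^e\colon\fa\to\overline{\fa}$ factors through a finite free complex over $S$ of
moderate size. Applying $-\lotimes_SS/s^N$ gives a factorization
\[
s^e\colon\ \fa/s^N\fa\longrightarrow G\longrightarrow\overline{\fa}/s^N\overline{\fa}
\]
in $\bD(R)$. Since $S/s^N$ is free of rank $N$ over $R$, the complex $G$ is a finite
free complex over $R$ of moderate size.

The image of $\beta_i$ in
$H_j(D^{j-1}\otimes_RG)=\Hom_{\bD(R)}(G^\vee[j],D^{j-1})$ is a map
$G^\vee[j]\to D^{j-1}$. Let $D^j$ be the cone of the sum of these maps. Then
$\beta_i$ maps to zero in $H_j(D^j\otimes_RG)$. Therefore $s^e\beta_i$ is zero in
$H_j(D^j\otimes_R\overline{\fa}/s^N\overline{\fa})$.

At a point of $Y_j$, write $\fa\cO_j=g\cO_j$. Since $\cO_j$ is normal, division by
$g$ maps $\overline{\fa}$ into $\cO_j$. So $s^e\beta_i/g$ is a boundary in
$D^j\otimes_R\cO_j/s^N$. Since $\cO_{j-1}$ is $j$-stable, Lemma \ref{lem:kernel}
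shows that every $j$-cycle of $D^{j-1}\otimes_R\cO_{j-1}/s^N$ is an $\cO_j$-linear
combination of the $\beta_i/g$. This proves ($*_j$).

\smallskip
\emph{Step 3: globalization.} Let $Y=Y_d$, with projections $p_j\colon Y\to Y_j$.
Consider the bounded complexes of sheaves of $S$-modules
\[
\cD^j=D^j\otimes_Rp_j^{-1}(\cO_{Y_j}/s^N)
\]
on $Y$, and the maps $\cD^0\to\dots\to\cD^d$. By ($*_j$), the map of homology
sheaves $\cH_j(\cD^{j-1})\to\cH_j(\cD^j)$ is killed by $s^e$.

Fix $z\in Z$, and let $\alpha_j$ be its class in $H_0\bR\Gamma(Y,\cD^j)$. We claim
that $s^{je}\alpha_j$ lifts to $H_0\bR\Gamma(Y,\tau_{\geq j+1}\cD^j)$, where
$\tau_{\geq}$ denotes canonical truncation. We use the triangles
\[
\tau_{\geq j+1}\cD^j\to\tau_{\geq j}\cD^j\to\cH_j(\cD^j)[j].
\]
For $j=0$, the cycle $z$ defines a class for $\tau_{\geq0}\cD^0$, and its image in
$\Gamma(Y,\cH_0(\cD^0))$ vanishes by ($*_0$). For $j\geq1$, the composite
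\[
\tau_{\geq j}\cD^{j-1}\xrightarrow{\ s^e\ }\tau_{\geq j}\cD^j\longrightarrow\cH_j(\cD^j)[j]
\]
is zero. So the claim for $j-1$ implies the claim for $j$.

All these sheaves are supported on the closed subset $\{s=0\}$ of $Y$, which has
dimension $d$. By Grothendieck's vanishing theorem they have no cohomology in
degrees above $d$. Hence $H_0\bR\Gamma(Y,\tau_{\geq d+1}\cD^d)=0$, and so
$s^{de}\alpha_d=0$.

\smallskip
\emph{Step 4: descent.} We have
\[
\bR\Gamma(Y,\cD^d)=D^d\otimes_R\bR\Gamma(Y,\cO_Y)\lotimes_SS/s^N .
\]
By Lemma \ref{lem:split}, the natural map from $D^d\otimes_RS/s^N$ to this complex
is split injective. Therefore $s^{de}z$ is zero in
\[
H_0(D^d\otimes_RS/s^N)=H_0(D^d)\otimes_kk[s]/s^N .
\]
Now choose $m=\max(r,2,dc_1+1)$. Then $de=dc_1m<N$, and so $z$ itself is zero in
$H_0(D^d)$.

The complex $Q=(D^d/D)[-1]$ is finite free of moderate size, and there is an exact
sequence $H_0(Q)\to H_0(D)\to H_0(D^d)$. With our choice of $m$, a moderate
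quantity is at most $(r+1)^c$ for some $c$ depending only on $d$.
\end{proof}

\begin{remark}\label{rem:localize}
Theorem \ref{thm:cover} holds with the same constant over any localization $T$ of
$R$. After multiplying its differentials by units, which does not change its
isomorphism class, a finite free complex over $T$ is extended from $R$. One then
contracts $Z$, applies the theorem over $R$, and localizes.
\end{remark}

\subsection{Two consequences for polynomial rings}

\begin{corollary}\label{cor:inner}
There is a constant $c$, depending only on $d$, such that a matrix of rank $r$
over $R$ has inner rank at most $(r+1)^c$.
\end{corollary}

\begin{proof}
Let $\Phi\colon R^a\to R^b$ have rank $r\geq1$. Apply Theorem \ref{thm:cover} to
$D=R^b$, placed in degree $0$, and $Z=\Phi(R^a)$. The image of $Q_0\to R^b$
contains $Z$. Since $R^a$ is free, $\Phi$ factors through $Q_0$.
\end{proof}

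\begin{theorem}\label{thm:syzygy}
There is a constant $c$, depending only on $d$, with the following property. Let
$T$ be $R$ or its localization at a prime, and let $C$ be a finite free complex
over $T$ in nonnegative degrees, of size at most $r$. If $i\geq\max(d-1,1)$, then
$C\to H_0(C)$ factors through a finite free complex $C'$ in nonnegative degrees,
of size at most $(r+1)^c$, such that $H_i(C)\to H_i(C')$ is zero.
\end{theorem}

\begin{proof}
We may assume $r\geq1$. Let $F$ be a finite free resolution of $H_0(C)$ of length
at most $d$, and let $\psi\colon C\to F$ lift the identity of $H_0(C)$. Put
$D=\cone(\psi)[-1]$, so that $D_j=C_j\oplus F_{j+1}$.

For $j>i$ we have $F_{j+1}=0$, so $D_j$ has rank at most $r$. The map
$F_{i+1}\to F_i$ is injective, so the $i$-cycles of $D$ inject into $C_i$ and form
a module of rank at most $r$. By Theorem \ref{thm:cover} and
Remark \ref{rem:localize}, applied to $D[-i]$, there is a map $Q\to D$ that is
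surjective on $H_i$, where $Q$ has size at most $(r+1)^c$. Since $H_i(F)=0$, the
composite $Q\to D\to C$ is also surjective on $H_i$.

Let $C''$ be the cone of this composite. Then $C\to C''$ is zero on $H_i$. The map
$\psi$ extends to a chain map $C''\to F$, because $D\to C\to F$ is null-homotopic.
Let $C'$ be the quotient of $C''$ by its terms of negative degree, and replace $c$
by $c+1$.
\end{proof}

\section{The weak dimension of products of regular rings}

We can now prove the main result. From here on $R$ no longer denotes a polynomial
ring.

\begin{theorem}\label{thm:main}
Let $d\geq 2$.
\begin{enumerate}
\item[{\em (i)}] Any product or ultraproduct of regular $\QQ$-algebras of
dimension at most $d$ has weak global dimension at most $2d-2$.
\item[{\em (ii)}] If $R$ is any regular ring of dimension $d$, then $R^{\NN}$
and the ultrapowers of $R$ along nonprincipal ultrafilters on $\NN$ have weak
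global dimension at least $2d-2$.
\end{enumerate}
In particular, equality holds in (ii) when $R$ contains $\QQ$.
\end{theorem}

An ultraproduct is a localization of the corresponding product, and localization
does not increase weak global dimension. So it is enough to prove (i) for products
and (ii) for ultrapowers.

\subsection{The upper bound}

The main point is to bound the flat dimension of a product of flat modules. We
begin with the case that follows directly from Theorem \ref{thm:syzygy}.

\begin{lemma}\label{lem:local}
Let $h\geq0$ and let $(k_\lambda)$ be a family of fields of characteristic $0$.
Let $T_\lambda$ be the local ring of $k_\lambda[x_1,\dots,x_h]$ at the origin, and
let $F_\lambda$ be a free $T_\lambda$-module. Then $P=\prod F_\lambda$ has flat
dimension at most $\max(h-2,0)$ over $T=\prod T_\lambda$.
\end{lemma}

\begin{proof}
Every module over a product of fields is flat, so assume $h\geq1$. Let $M$ be a
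finitely presented $T$-module, let $i\geq\max(h-1,1)$, and let
$\alpha\in\Tor_i^T(M,P)$. Choose a free resolution $G$ of $M$ with $G_0$ and $G_1$
of finite rank. A cycle representing $\alpha$ involves finitely many basis
elements. So $\alpha$ comes from $H_i(C\otimes_TP)$ for a finite free subcomplex
$C\subseteq G$ containing $G_0$ and $G_1$.

We have $C=\prod C_\lambda$, where the $C_\lambda=C\otimes_TT_\lambda$ all have the
same size, and $M=\prod H_0(C_\lambda)$. Theorem \ref{thm:syzygy} gives maps
$C_\lambda\to C'_\lambda\to H_0(C_\lambda)$, with the size of $C'_\lambda$ bounded
independently of $\lambda$. Because of this bound, $C'=\prod C'_\lambda$ is a
complex of finitely generated projective $T$-modules in nonnegative degrees, and
$C'\otimes_TP=\prod(C'_\lambda\otimes F_\lambda)$. Hence the map
\[
H_i(C\otimes_TP)=\prod\bigl(H_i(C_\lambda)\otimes F_\lambda\bigr)\longrightarrow
\prod\bigl(H_i(C'_\lambda)\otimes F_\lambda\bigr)=H_i(C'\otimes_TP)
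\]
is zero. The map $C'\to M$ lifts to $C'\to G$, and the composite $C\to C'\to G$ is
homotopic to the inclusion. Thus $\alpha=0$.
\end{proof}

\begin{proposition}\label{prop:flat}
Let $(R_\lambda)$ be regular $\QQ$-algebras of dimension at most $d$, where
$d\geq2$, and let $F_\lambda$ be a flat $R_\lambda$-module. Then
$P=\prod F_\lambda$ has flat dimension at most $d-2$ over $A=\prod R_\lambda$.
\end{proposition}

\begin{proof}
Let $M$ be an $A$-module, put $X=P\lotimes_AM$, and suppose $H_i(X)\neq0$. We must
show that $i\leq d-2$.

Call a sequence $y=(y_1,\dots,y_h)$ in $A$ \emph{weakly regular} if each $y_j$ is a
nonzerodivisor modulo the previous ones. Since $A/(y)=\prod R_\lambda/(y)$, this can
be checked in each factor. In particular, $A/(y)=0$ if $h>d$. So we may choose a
weakly regular sequence $y$, possibly empty, of maximal length $h\leq d$ such that
\[
H=H_{i+h}\bigl(X\lotimes_AA/(y)\bigr)\neq0 .
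\]
If $y'$ is a nonzerodivisor on $A/(y)$, then the kernel of $y'$ on $H$ is a quotient
of $H_{i+h+1}(X\lotimes_AA/(y,y'))$, which is zero by maximality. Hence $H$ injects
into its localization at all nonzerodivisors. If $B$ is the total quotient ring of
$A/(y)$, we obtain
\begin{equation}\label{eq:nonzero}
H_{i+h}\bigl((P\lotimes_AB)\lotimes_B(M\lotimes_AB)\bigr)\neq0 .
\end{equation}

The ring $B$ is the product of the total quotient rings of the $R_\lambda/(y)$. As
$R_\lambda$ is Cohen--Macaulay, we can write $B=\prod_\iota B_\iota$, where each
$B_\iota$ is an Artinian ring $(R_\lambda)_\fp/(y)$ with $\fp$ of height $h$. The
sequence $y$ is weakly regular on $P$, and denominators can be chosen factor by
factor. Therefore $P\lotimes_AB$ is the module
$\prod_\iota(F_\lambda\otimes_{R_\lambda}B_\iota)$, where $\lambda$ is the index
that $\iota$ comes from. Each factor is flat over the Artinian local ring $B_\iota$,
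and hence free.

By the Cohen structure theorem, $B_\iota\cong k_\iota[[x_1,\dots,x_h]]/(y)$ for a
field $k_\iota$ of characteristic $0$. Truncating the $y_j$ at high order does not
change the ideal they generate. So $B_\iota=T_\iota/(g_{\iota,1},\dots,g_{\iota,h})$,
where $T_\iota$ is as in Lemma \ref{lem:local} and the $g_{\iota,j}$ form a regular
sequence. Put $T=\prod T_\iota$, so that $B=T/(g_1,\dots,g_h)$. Lift our free
$B_\iota$-modules to free $T_\iota$-modules, and let $P'$ be their product. Then
$P\lotimes_AB\cong P'\lotimes_TB$. By Lemma \ref{lem:local}, this module has flat
dimension at most $\max(h-2,0)$ over $B$.

On the other hand $\fd_AB\leq h$, so $M\lotimes_AB$ has no homology above degree
$h$. Now \eqref{eq:nonzero} gives $i+h\leq\max(h-2,0)+h$, and so $i\leq d-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
A finitely presented module $M$ over $A=\prod R_\lambda$ is a product of finitely
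generated $R_\lambda$-modules. Each of these has a projective resolution of length at
most $d$. The product of these resolutions is an exact sequence
\[
0\to P_d\to\dots\to P_0\to M\to0,
\]
and $\fd_AP_j\leq d-2$ by Proposition \ref{prop:flat}. Hence $\fd_AM\leq2d-2$. Every
module is a filtered colimit of finitely presented ones, so $\wdim A\leq 2d-2$.
\end{proof}

\subsection{The lower bound}

In this subsection $(R,\fm)$ is a regular local ring of dimension $d$, of any
characteristic. A finitely generated module $\Omega$ satisfies $(S_l)$ if
$\operatorname{depth}\Omega_\fp\geq\min(l,\operatorname{ht}\fp)$ for all primes
$\fp$. The next lemma is a weak form of the construction in \cite{Bru76}.

\begin{lemma}\label{lem:bruns}
If $\Omega$ has rank $\rho$ and satisfies $(S_l)$ with $l\geq1$, then there is an
exact sequence $0\to\Omega\to R^{l\rho}\to\Omega'\to0$ in which $\Omega'$ satisfies
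$(S_{l-1})$.
\end{lemma}

\begin{proof}
The module $\Omega$ is torsion free, and it is free at primes of height at most $l$.
Suppose that $j<l$ and that we have $j\rho$ elements generating $\Omega^\vee$ at all
primes of height less than $j$. They fail to generate at only finitely many primes
of height $j$. Over the semilocalization at these primes $\Omega^\vee$ is free of
rank $\rho$, so $\rho$ further elements generate it there.

By induction we get a map $\Omega\to R^{l\rho}$ that is split injective at all
primes of height less than $l$. It is therefore injective, and its cokernel
$\Omega'$ is free at these primes. At the other primes $\Omega'$ has depth at least
$l-1$, by the depth lemma.
\end{proof}

For a system of parameters $y=(y_1,\dots,y_d)$ and $q\geq1$, define
\[
\Omega(y,q)=\coker\bigl(R^q\to R^{q+d-1}\bigr),\qquad
f_l\mapsto y_1e_l+y_2e_{l+1}+\dots+y_de_{l+d-1},
\]
where $(f_l)$ and $(e_l)$ are the standard bases. This is the matrix that defines
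the Schwarzenberger bundles on projective space.

Let $\fp\neq\fm$ be a prime, and let $j$ be least with $y_j\notin\fp$. Modulo $\fp$,
rows $j,\dots,j+q-1$ of the matrix form an invertible triangular matrix. This has
two consequences.
\begin{enumerate}
\item[(1)] The matrix is injective, and $\Omega(y,q)$ is locally free of rank $d-1$
away from $\fm$. Hence $\Omega(y,q)$ satisfies $(S_{d-1})$. By
Lemma \ref{lem:bruns} there is an exact sequence
\begin{equation}\label{eq:resolution}
0\to\Omega(y,q)\to R^{b_{d-2}}\to\dots\to R^{b_0}\to M(y,q)\to0,
\end{equation}
in which the $b_j$ depend only on $d$.
\item[(2)] The $2d-2$ elements $e_1,\dots,e_{d-1},e_{q+1},\dots,e_{q+d-1}$ generate a
submodule of finite colength in $\Omega(y,q)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
The ultrapower of a localization is a localization of the ultrapower, so we may
assume that $R$ is local. Let $A$ be its ultrapower. We write $\ulim_q$ for the
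ultraproduct of a sequence of $R$-modules; this is an exact functor to $A$-modules.
Let $x$ be a regular system of parameters of $R$. It is a regular sequence in $A$,
so $\wdim A\geq d$. This settles the case $d=2$, and we assume $d\geq3$.

Put
\[
\Omega=\ulim_q\Omega(x,q),\qquad M=\ulim_qM(x,q),\qquad P=\ulim_qR^{q+d-1}.
\]
The ultraproduct of the sequences \eqref{eq:resolution} shows that $\Omega$ is a
$(d-1)$-th syzygy of $M$ in a resolution that begins with the finite free modules
$A^{b_0},\dots,A^{b_{d-2}}$. Tensoring with $P$, we find
\[
\Tor^A_{d-2}(M,P)=\coker\Bigl(\Omega\otimes_AP\longrightarrow
\ulim_q\bigl(\Omega(x,q)\otimes_RR^{q+d-1}\bigr)\Bigr).
\]
An element of the image is, for almost all $q$, a sum of a fixed number of
decomposable tensors. But $\sum_le_l\otimes e_l$ has tensor rank $q+d-1$ modulo
$\fm$. Since the ultrafilter is nonprincipal, $\Tor_{d-2}^A(M,P)\neq0$.

By (2), there is $t_q\geq1$ such that $x_1^{t_q},\dots,x_d^{t_q}$ multiply
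$\Omega(x,q)$ into a submodule generated by $2d-2$ elements. The number of these
generators does not depend on $q$. So the elements $y_j=(x_j^{t_q})_q$ of $A$
annihilate $\Tor^A_{d-2}(M,P)$.

Now write $x^{t_q}=(x_1^{t_q},\dots,x_d^{t_q})$, and put
\[
\Omega'=\ulim_q\Omega(x^{t_q},q+d-1),\qquad M'=\ulim_qM(x^{t_q},q+d-1).
\]
By (1) there is an exact sequence $0\to P\to P'\to\Omega'\to0$, where
$P'=\ulim_qR^{q+2d-2}$. Its first map has the form $\sum_jy_j\psi_j$ for $A$-linear
maps $\psi_j\colon P\to P'$, and so induces zero on $\Tor_{d-2}^A(M,-)$. Since
$\Omega'$ is a $(d-1)$-th syzygy of $M'$, we obtain a surjection
\[
\Tor^A_{2d-2}(M,M')=\Tor^A_{d-1}(M,\Omega')\twoheadrightarrow\Tor^A_{d-2}(M,P)\neq0 .
\qedhere
\]
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(1)] The nonvanishing of $\Tor^A_{d-2}(M,P)$ shows that
Proposition \ref{prop:flat} is sharp. By the proof of Lemma \ref{lem:local}, it also
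shows that for $d\geq3$ Theorem \ref{thm:syzygy} fails in degree $i=d-2$, whatever
function of $r$ is allowed as the bound.
\item[(2)] A ring whose ideals are generated by at most $\aleph_l$ elements, with $l$
finite, has global dimension at most its weak global dimension plus $l+1$
\cite{Oso68}. So $\CC[x_1,\dots,x_d]^{\NN}$ has finite global dimension whenever
$2^{\aleph_0}<\aleph_\omega$. For $d\geq2$, the continuum hypothesis gives the bound
$2d$.
\item[(3)] Characteristic zero enters the upper bound through the Taylor expansions,
through the theory of multiplier ideals, and through the computation of the order of
$ds$ in Lemma \ref{lem:roots}. We do not know whether Theorem \ref{thm:main}(i) holds
in mixed characteristic.
\end{enumerate}
\end{remark}

\small
\begin{thebibliography}{EGOW}

\bibitem[Asc05]{Asc05}
M.~Aschenbrenner, \emph{Bounds and definability in polynomial rings},
Q.~J. Math. \textbf{56} (2005), 263--300.

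\bibitem[Bru76]{Bru76}
W.~Bruns, \emph{``Jede'' endliche freie Aufl\"osung ist freie Aufl\"osung eines von
drei Elementen erzeugten Ideals}, J. Algebra \textbf{39} (1976), 429--439.

\bibitem[Dem92]{Dem92}
J.-P. Demailly, \emph{Regularization of closed positive currents and intersection
theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem[DEL00]{DEL00}
J.-P. Demailly, L.~Ein, and R.~Lazarsfeld, \emph{A subadditivity property of
multiplier ideals}, Michigan Math. J. \textbf{48} (2000), 137--156.

\bibitem[DS78]{DS78}
W.~Dicks and E.~D. Sontag, \emph{Sylvester domains}, J. Pure Appl. Algebra
\textbf{13} (1978), 243--275.

\bibitem[EGOW]{EGOW}
K.~Efremenko, A.~Garg, R.~Oliveira, and A.~Wigderson, \emph{Barriers for rank
methods in arithmetic complexity}, arXiv:1710.09502.

\bibitem[ELS03]{ELS03}
L.~Ein, R.~Lazarsfeld, and K.~E. Smith, \emph{Uniform approximation of Abhyankar
valuation ideals in smooth function fields}, Amer. J. Math. \textbf{125} (2003),
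409--440.

\bibitem[Gla89]{Gla89}
S.~Glaz, \emph{Commutative coherent rings}, Lecture Notes in Math., vol. 1371,
Springer, 1989.

\bibitem[JL89]{JL89}
C.~U. Jensen and H.~Lenzing, \emph{Model theoretic algebra with particular emphasis
on fields, rings, modules}, Gordon and Breach, 1989.

\bibitem[Kov00]{Kov00}
S.~J. Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J.
\textbf{102} (2000), 187--191.

\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Oso68]{Oso68}
B.~L. Osofsky, \emph{Upper bounds on homological dimensions}, Nagoya Math. J.
\textbf{32} (1968), 315--322.

\bibitem[Sei66]{Sei66}
A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math.
\textbf{16} (1966), 167--173.

\bibitem[Sou70]{Sou70}
J.-P. Soublin, \emph{Anneaux et modules coh\'erents}, J. Algebra \textbf{15} (1970),
455--472.

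\end{thebibliography}

\end{document}
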